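\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\p{\partial}
\def\cL{{\mathcal L}}
\def\cH{{\mathcal H}}
\def\cQ{{\mathcal Q}}
\def\cU{{\mathcal U}}
\def\cC{{\mathcal C}}
\def\g{{\mathfrak g}}
\def\by{\bar y}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Two-phase obstacle problem for H\"ormander operators]{Optimal regularity for the two-phase obstacle problem for H\"ormander operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the two-phase obstacle problem
\[
\sum_{i=1}^m X_i^2u + X_0u = \lambda_+1_{\{u>0\}}-\lambda_-1_{\{u<0\}},
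\]
where $X_0,\dots,X_m$ are arbitrary smooth vector fields satisfying H\"ormander's condition. We prove that $X_iX_ju$ and $X_0u$ are locally bounded, which is optimal. The same holds for any bounded right-hand side $f(x,u)$ that is nondecreasing in $u$ and Dini continuous in $x$. In Carnot groups of any step we also show that, near a branch point, the free boundary consists of two Lipschitz graphs with continuous horizontal normals.

The Euclidean theory rests on monotonicity formulas which are not available here. We replace them by a norm on quadratic harmonic polynomials which is almost monotone along the rescalings of a solution.
\end{abstract}

\maketitle

\section{Introduction and Main results}

Uraltseva \cite{U} showed that solutions of the two-phase obstacle problem
\begin{equation}\label{eq:euclid}
\Delta u=\l_+1_{\{u>0\}}-\l_-1_{\{u<0\}},\qquad \l_\pm>0,
\end{equation}
have locally bounded second derivatives. Shahgholian \cite{S} extended this to $\Delta u=f(x,u)$ with $f$ Lipschitz in $x$ and $\p_uf\ge -C$, and less regular coefficients are treated in \cite{LSE,IMN}. Shahgholian, Uraltseva and Weiss proved that the free boundary is the union of two $C^1$ graphs near a branch point \cite{SUW1,SUW2}, and then treated the heat operator \cite{SUW3}. Their main tool, as in \cite{U,S}, is the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}.

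Here we replace the Laplacian by a H\"ormander operator
\[
L=\sum_{i=1}^mX_i^2+X_0 .
\]
Thus $X_0,\dots,X_m$ are smooth real vector fields on an open set $\Omega\subset\R^n$ which, with their commutators, span $\R^n$ at each point. This class contains the sub-Laplacians of Carnot groups and their heat operators, Grushin operators, and Kolmogorov--Fokker--Planck operators.

The \emph{one-phase} obstacle problem has been studied for many such $L$. Optimal regularity is proved in \cite{DGS} for Carnot groups, in \cite{FNPP} for Kolmogorov operators and in \cite{Fr} for parabolic operators of H\"ormander type. The free boundary in groups of step two is studied in \cite{DGP}. Magnani and Minne \cite{MM} proved optimal regularity for the no-sign problem $Lu=f1_{\{u\ne0\}}$ in Carnot groups. To our knowledge, the theorems on \eqref{eq:euclid} have had no counterpart even in the first Heisenberg group.

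There are two obstructions. First, the one-phase and no-sign arguments use the sign of $u$, or the fact that the right-hand side switches off only where the second derivatives vanish. Neither helps when $u$ is close to a large quadratic harmonic polynomial which changes sign. This is the configuration that destroys $C^{1,1}$ regularity when the sign of the nonlinearity is reversed \cite{AW}. Second, the tools that exclude it for the Laplacian are missing. The natural Alt--Caffarelli--Friedman functional is not monotone in the Heisenberg group or in other Carnot groups \cite{FF,FG}, and a general $L$ has no symmetries along which to differentiate the equation.

Let $f:\Omega\times\R\to\R$ be bounded and nondecreasing in its second variable. Assume that $|f(x,t)-f(x',t)|\le\omega(|x-x'|)$ for a nondecreasing function $\omega$, and that
\[
\Lambda:=\sup|f|+\int_0^1\frac{\omega(r)}r\,dr<\infty .
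\]
We call $u\in L^2(\Omega)$ a solution if the distribution $Lu$ is a function and
\begin{equation}\label{eq:main}
f(x,u(x)-)\le Lu(x)\le f(x,u(x)+)\qquad\text{for a.e. }x\in\Omega .
\end{equation}
This includes the two-phase problem
\begin{equation}\label{eq:two}
Lu=\l_+1_{\{u>0\}}-\l_-1_{\{u<0\}}
\end{equation}
with bounded, Dini continuous $\l_\pm\ge0$.

\begin{theorem}\label{thm:reg}
Let $u$ solve \eqref{eq:main} and let $\Omega'\Subset\Omega$. Then
\[
\sum_{i,j=1}^m\|X_iX_ju\|_{L^\infty(\Omega')}+\|X_0u\|_{L^\infty(\Omega')}\le C\big(\|u\|_{L^2(\Omega)}+\Lambda\big),
\]
where $C$ depends only on the vector fields, $\Omega'$ and $\Omega$.
\end{theorem}

This is optimal, since $Lu$ is in general discontinuous. Our second result concerns the sub-Laplacian $L=\sum X_i^2$ of a Carnot group, which we identify with $\R^N$ by exponential coordinates. Write $\nabla_H=(X_1,\dots,X_m)$. A \emph{branch point} is a point of $\p\{u>0\}\cap\p\{u<0\}$ at which $\nabla_Hu=0$. The \emph{horizontal normal} of a Lipschitz graph is the normalization of $(X_1\cdot\mathbf n,\dots,X_m\cdot\mathbf n)$, where $\mathbf n$ is the upward Euclidean normal at a point of differentiability.

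\begin{theorem}\label{thm:fb}
Let $u$ solve \eqref{eq:two} in an open subset of a Carnot group, with constants $\l_\pm>0$, and let $0$ be a branch point. Then there are a unit vector $e$ in the first layer and Lipschitz functions $\varphi_-\le\varphi_+$ on $e^\perp$ such that, near $0$,
\[
\{u>0\}=\{y'+te:\ t>\varphi_+(y')\},\qquad \{u<0\}=\{y'+te:\ t<\varphi_-(y')\}.
\]
The horizontal normal of each graph extends continuously to all of its points near $0$, and equals $e$ at $0$.
\end{theorem}

Already for the Laplacian the normal need not be Dini continuous \cite{SUW2}.

To prove Theorem \ref{thm:reg} we follow, from scale to scale, a projection of $u$ onto quadratic harmonic polynomials. This method goes back to \cite{ASW,ALS} and is used in Carnot groups in \cite{MM}. For the Laplacian, Indrei, Minne and Nurbekyan \cite{IMN} observed that a positive jump of $f$ makes a large projection shrink. Du, Tang and Wang \cite{DTW} combined such a decrease with a summable bound at the scales where the affine part of $u$ dominates, and we use the same two regimes. As in \cite{KS}, an estimate with a logarithmic loss is proved first and then used to sum the errors in the almost monotone quantity.

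The decrease in \cite{IMN,DTW} comes from the orthogonality of spherical harmonics, which has no analogue for a general $L$. The new ingredient is Lemma \ref{lem:key}. The coefficients of the projection that correspond to $X_0$ and $[X_i,X_j]$ are always damped, because the fundamental solution is nonnegative. When these coefficients are relatively small, the problem is nearly Euclidean and the remaining ones are damped. A suitably weighted norm therefore decreases.

We do not study the free boundary outside Carnot groups, and we do not know whether the graphs in Theorem \ref{thm:fb} are $C^1$ in the Euclidean sense.

Section \ref{sec:prelim} fixes notation and recalls the linear theory. Section \ref{sec:subopt} contains the estimate with a logarithmic loss, and Section \ref{sec:growth} removes the loss. Theorem \ref{thm:reg} is deduced in Section \ref{sec:reg}, and Theorem \ref{thm:fb} is proved in Section \ref{sec:fb}.

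\section{Preliminary Analysis}\label{sec:prelim}

\subsection{Definitions and Notation}

Give $X_0$ the weight $w_0=2$ and $X_1,\dots,X_m$ the weights $w_i=1$. We allow $X_0\equiv0$. Fix $x_0\in\Omega$, and choose $s\ge3$ so that the commutators of weight at most $s$ span $\R^n$ at $x_0$.

Let $\g$ be the free Lie algebra on generators $Y_0,\dots,Y_m$ of these weights, modulo the commutators of weight greater than $s$. Choose a basis $\{Y_\alpha\}$ of commutators which contains the generators and the $[Y_i,Y_j]$, $1\le i<j\le m$. Exponential coordinates identify $\g$ and its group $G$ with $\R^N$, and we regard the $Y_\alpha$ as left-invariant fields. Let $\delta_r$ be the dilations of $G$ and $Q>2$ its homogeneous dimension. Let $B_1$ be the Euclidean unit ball and $B_r=\delta_rB_1$. Until Section \ref{sec:fb}, $\|\cdot\|_2$ is the norm of $L^2(B_1)$. The model operator and its adjoint are
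\[
\cL=\sum_{i=1}^mY_i^2+Y_0,\qquad \cL^*=\sum_{i=1}^mY_i^2-Y_0 .
\]

For $y\in G$, let $\by\in\R^m$ be its coordinates of weight one and $z=(z_0,(z_{ij})_{i<j})$ its coordinates of weight two. A \emph{linear} function means a linear function of $\by$. On functions of $\by$ alone, $\cL$ acts as the Laplacian of $\R^m$. The homogeneous polynomials of weight two are
\begin{equation}\label{eq:P}
P(y)=\tfrac12A\by\cdot\by+b\cdot z,\qquad A=A^T,\qquad\text{and}\quad \cL P=\tr A+b_0 .
\end{equation}
Let $\cH$ be the space of those with $\cL P=0$. An element of $\cH$ is determined by $b$ and the trace-free part $A^\circ$ of $A$, and these can be prescribed freely. Let $\cQ$ be the space of sums $a+\ell+P$ with $a$ constant, $\ell$ linear and $P\in\cH$. We write $|\cdot|$ for a fixed norm on $\cQ$, with $|\ell|=|\nabla\ell|$ for linear $\ell$.

\subsection{Basic Properties of the Operator}

We first recall the lifting and approximation theorem of Rothschild and Stein \cite{RS}. For operators with drift see \cite{BBP}, or the statement in \cite[Section 3.1]{BZ}.

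\begin{proposition}\label{prop:RS}
There are smooth fields $\tilde X_i=X_i+\sum_lc_{il}(x,h)\p_{h_l}$ near $(x_0,0)\in\R^n\times\R^{N-n}$, a compact neighborhood $\cU$ of this point, and $r_0>0$ with the following properties. Let $\tilde X_\alpha$ be the commutator corresponding to $Y_\alpha$. For $\xi\in\cU$, the map
\[
\Phi_\xi(y)=\exp\Big(\sum_\alpha y_\alpha\tilde X_\alpha\Big)\xi
\]
is smooth in $(\xi,y)$ and is a diffeomorphism of a neighborhood of $\overline{B_{r_0}}$ onto its image. For $r\le r_0$, the pull-back $V_i^{\xi,r}$ of $r^{w_i}\tilde X_i$ by $\Phi_\xi\circ\delta_r$ satisfies
\begin{equation}\label{eq:approx}
\|V_i^{\xi,r}-Y_i\|_{C^k(B_1)}\le C_kr\qquad\text{for all }k\ge0,\ \xi\in\cU .
\end{equation}
\end{proposition}

Inequality \eqref{eq:approx} is the rescaled form of the usual statement that $\tilde X_i-Y_i$ has local degree at most $w_i-1$. Put $\tilde L=\sum\tilde X_i^2+\tilde X_0$ and $L_r=\sum(V_i^{\xi,r})^2+V_0^{\xi,r}$. Constants below never depend on $\xi\in\cU$, and we will decrease $r_0$ finitely many times. We have
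\begin{equation}\label{eq:poly}
|L_r(a+\ell+P)|\le C\big(r^2|\ell|+r|P|\big)\quad\text{in }B_1,\qquad a+\ell+P\in\cQ .
\end{equation}
For $P$ this follows from \eqref{eq:approx}. For $\ell$, note that $\Phi_\xi$ maps coordinate axes to the integral curves of the $\tilde X_\alpha$ through $\xi$. Hence the smooth function $\psi=\tilde L(\ell\circ\Phi_\xi^{-1})$ vanishes at $\xi$, while $L_r\ell=r\,\psi\circ\Phi_\xi\circ\delta_r$.

The next statement is H\"ormander's estimate \cite{H} for the compact family of operators $L_r$, $\xi\in\cU$, $0\le r\le r_0$, where $L_0=\cL$. For the uniformity in parameters see \cite[Theorem B.1]{CHT}. The estimate extends from smooth functions by the usual mollification argument.

\begin{proposition}\label{prop:sub}
There are $\kappa>0$ and $C$ such that $\|w\|_{H^\kappa(B_{1/2})}\le C(\|w\|_2+\|L_rw\|_2)$ whenever $r\le r_0$ and $w,L_rw\in L^2(B_1)$.
\end{proposition}

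Finally, we need the fundamental solution of $\cL^*$.

\begin{proposition}\label{prop:Gamma}
There is $\Gamma\ge0$, smooth away from $0$ and homogeneous of degree $2-Q$, such that $-\cL^*\Gamma$ is the Dirac mass at $0$. If $\Gamma(y)>0$, then $\Gamma>0$ along each of the curves
\[
\tau\mapsto y\cdot(\tau Y),\quad \tau\in\R,\ Y\in\operatorname{span}(Y_1,\dots,Y_m),\qquad\qquad \tau\mapsto y\cdot(\tau Y_0),\quad\tau\ge0,
\]
provided the curve avoids $0$.
\end{proposition}

Existence is \cite[Theorem 2.1]{Fo}, and $\Gamma\ge0$ follows from the weak maximum principle because $\Gamma\to0$ at infinity. The last assertion is Bony's strong maximum principle \cite[Section 3]{Bo}: zeros of a nonnegative solution of $\cL^*w=0$ propagate along the fields $Y$ in both directions, and forward along the drift $-Y_0$.

\section{Suboptimal Regularity}\label{sec:subopt}

This section uses only that $Lu$ is bounded. For $0<\theta\le\frac14$ put $Dw=\theta^{-2}w\circ\delta_\theta$. Then $D(a+\ell+P)=\theta^{-2}a+\theta^{-1}\ell+P$.

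\begin{lemma}\label{lem:step}
There are $\theta\in(0,\frac14]$, $r_0>0$ and $C$ such that, for $r\le r_0$ and $w,L_rw\in L^2(B_1)$,
\[
\dist_{L^2(B_1)}(Dw,\cQ)\le\tfrac12\|w\|_2+C\|L_rw\|_2 .
\]
\end{lemma}

\begin{proof}
Suppose that $\cL w=0$ in $B_{1/2}$ and $\|w\|_{L^2(B_{1/2})}\le1$. By hypoellipticity the derivatives of $w$ of order at most three are bounded in $B_{1/4}$ by a fixed constant. Let $q$ be the part of weight at most two of the Taylor series of $w$ at $0$. Then $\cL q=\cL w(0)=0$, so $q\in\cQ$, and $\|Dw-Dq\|_2\le C_0\theta$. Fix $\theta$ with $C_0\theta\le\frac14$.

If the lemma fails for this $\theta$, there are points $\xi_j$, radii $\rho_j\to0$ and functions $w_j$ with $\|w_j\|_2=1$ and $\dist(Dw_j,\cQ)>\frac12+j\|L_{\rho_j}w_j\|_2$. The left side is bounded, so $\|L_{\rho_j}w_j\|_2\to0$. By Proposition \ref{prop:sub} a subsequence converges in $L^2(B_{1/2})$. By \eqref{eq:approx} the limit solves $\cL w=0$. It also satisfies $\dist(Dw,\cQ)\ge\frac12$, which contradicts the first paragraph.
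\end{proof}

Fix this $\theta$ and set $r_k=\theta^kr_0$. Let $u$ solve \eqref{eq:main}. Dividing $u$ and $f$ by a constant, we assume until the end of Section \ref{sec:reg} that
\[
\|u\|_{L^2(\Omega)}+\Lambda\le1 .
\]
We regard $u$ and $g=Lu$ as functions of $(x,h)$ which do not depend on $h$, so that $\tilde Lu=g$. For $\xi\in\cU$ define
\[
u_k=r_k^{-2}\,u\circ\Phi_\xi\circ\delta_{r_k},\qquad g_k=g\circ\Phi_\xi\circ\delta_{r_k}.
\]
Then $u_{k+1}=Du_k$, $L_{r_k}u_k=g_k$, $|g_k|\le1$ and $\|u_0\|_2\le C$.

\begin{lemma}\label{lem:subopt}
There are a constant $a$, a linear function $\ell$ with $|\ell|\le C$, and $R_k\in\cH$ such that the functions $h_k=r_k^{-2}a+r_k^{-1}\ell$ satisfy
\[
\|u_k-h_k-R_k\|_2\le C,\qquad |R_k|\le C(1+k)\qquad\text{for all }k\ge0 .
\]
\end{lemma}

\begin{proof}
Let $q_k=a_k+\ell_k+R_k$ be the orthogonal projection of $u_k$ onto $\cQ$ in $L^2(B_1)$. Put $d_k=\|u_k-q_k\|_2$ and $m_k=r_k|\ell_k|+|R_k|$. Lemma \ref{lem:step}, applied to $u_k-q_k$, and \eqref{eq:poly} give
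\begin{equation}\label{eq:dk}
d_{k+1}\le\tfrac12d_k+C+Cr_km_k .
\end{equation}
Since $q_{k+1}-Dq_k$ is the projection of $D(u_k-q_k)$,
\begin{equation}\label{eq:qk}
|q_{k+1}-Dq_k|\le Cd_k,\qquad\text{and so}\qquad m_{k+1}\le m_k+C_1d_k .
\end{equation}
Thus $S_k=m_k+2C_1d_k$ satisfies $S_{k+1}\le(1+Cr_k)S_k+C$, which gives $S_k\le C(1+k)$. Now $r_km_k$ is bounded, so $d_k\le C$ by \eqref{eq:dk}. By \eqref{eq:qk},
\[
|r_{k+1}^2a_{k+1}-r_k^2a_k|\le Cr_k^2,\qquad|r_{k+1}\ell_{k+1}-r_k\ell_k|\le Cr_k .
\]
Hence $r_k^2a_k\to a$ and $r_k\ell_k\to\ell$, with $|\ell|\le C$ and $|a_k+\ell_k-h_k|\le C$.
\end{proof}

\section{Optimal Growth via an Almost Monotone Norm}\label{sec:growth}

Our aim is to remove the factor $1+k$ from Lemma \ref{lem:subopt}. We begin by constructing a projection onto $\cH$ whose change from one scale to the next can be computed exactly.

For a distribution $w$ on $B_1$ and $\psi\in C_c^\infty(B_1)$, the function
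\[
(w\star\psi)(y)=\int w(y\cdot y')\psi(y')\,dy'
\]
is smooth near $0$. By left invariance, $w\star\cL^*\psi=(\cL w)\star\psi$. If $v$ is smooth near $0$, write the weight two part of its Taylor series as in \eqref{eq:P}, and let $Jv$ be the element of $\cH$ with the same $A^\circ$ and $b$. Note that $JDv=Jv$.

Fix a radial, radially nonincreasing $\eta\in C_c^\infty(B_1)$ which equals $1$ near $0$. Let $\mu\in C_c^\infty(B_1)$ be the sum of $\cL^*(\eta\Gamma)$ and the Dirac mass at $0$, and let
\[
\phi=(\eta-\eta\circ\delta_{1/\theta})\,\Gamma\in C_c^\infty(B_1\setminus\{0\}),\qquad\phi\ge0 .
\]
Define
\[
Tw=J(w\star\mu),\qquad \Pi w=J(w\star\phi).
\]
The coefficients of $Tw$ and $\Pi w$ are pairings of $w$ with finitely many fixed functions in $C_c^\infty(B_1)$. Clearly $\Pi1=0$. For $q=a+\ell+P\in\cQ$ we have $q\star\mu=q+(\cL q)\star(\eta\Gamma)=q$, so $Tq=P$.

\begin{lemma}\label{lem:identity}
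For $w\in L^2(B_1)$ we have $TDw=Tw-\Pi\cL w$.
\end{lemma}

\begin{proof}
Put $\mu_\theta=\theta^{-Q}\mu\circ\delta_{1/\theta}$. A change of variables gives $(Dw)\star\mu=D(w\star\mu_\theta)$, and the homogeneity of $\Gamma$ gives $\mu-\mu_\theta=\cL^*\phi$. Therefore $TDw=J(w\star\mu_\theta)=Tw-J((\cL w)\star\phi)$.
\end{proof}

Set $P_k=Tu_k$. Lemma \ref{lem:subopt} shows that $|P_k-R_k|\le C$, and therefore
\begin{equation}\label{eq:exp}
\|u_k-h_k-P_k\|_2\le C,\qquad|P_0|\le C,\qquad\|u_k-h_k\|_2\le C(1+k).
\end{equation}
We have $\cL u_k=g_k-(L_{r_k}-\cL)(u_k-h_k)-L_{r_k}h_k$. In $\Pi$ of the middle term we move the derivatives onto the test functions, and use \eqref{eq:approx} and the last bound in \eqref{eq:exp}. For the last term we use \eqref{eq:poly}. Lemma \ref{lem:identity} then yields
\begin{equation}\label{eq:rec}
|P_{k+1}-P_k+\Pi g_k|\le C(1+k)r_k .
\end{equation}
In particular $|P_{k+1}-P_k|\le C$, and the errors in \eqref{eq:rec} are summable.

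The next two lemmas describe $\Pi$ on the characteristic functions that approximate $g_k$.

\begin{lemma}\label{lem:affine}
Let $a$ be a constant and $\ell$ linear, not both zero. If $|a|\ge|\ell|$, then $\Pi1_{\{a+\ell>0\}}=0$. If $|a|<|\ell|$, then $|\Pi1_{\{a+\ell>0\}}|\le C|a|/|\ell|$.
\end{lemma}

\begin{proof}
In the first case $a+\ell$ has constant sign in $B_1$. In the second, $w=\frac12(\ell^+/|\ell|)^2$ satisfies $Dw=w$ and $\cL w=1_{\{\ell>0\}}$, so $\Pi1_{\{\ell>0\}}=0$ by Lemma \ref{lem:identity}. The sets $\{\ell>0\}$ and $\{a+\ell>0\}$ differ in $B_1$ by a set of measure at most $C|a|/|\ell|$.
\end{proof}

\begin{lemma}\label{lem:key}
There are an inner product on $\cH$, with norm $\|\cdot\|$, and a constant $c_0>0$ such that
\[
\langle P,\Pi1_{\{P>0\}}\rangle\ge c_0\|P\|\qquad\text{for all }P\in\cH .
\]
\end{lemma}

\begin{proof}
Let $P\in\cH\setminus\{0\}$ have coefficients $(A^\circ,b)$, and let $(\hat A^\circ,\hat b)$ be those of $\Pi1_{\{P>0\}}$. The latter depend continuously on $P$, because $\{P=0\}$ is a null set.

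\emph{Step 1: if $b\ne0$, then $\Gamma>0$ at some point of $\{P=0\}\setminus\{0\}$.} The set $\{\Gamma>0\}$ is open and nonempty. Choose $y$ in it at which $P\ne0$, at which some coordinate of weight three is nonzero, and at which each $Y_iP$, $1\le i\le m$, is nonzero unless it vanishes identically. The curves of Proposition \ref{prop:Gamma} starting at $y$ then avoid $0$, so it suffices to find a zero of $P$ on one of them. Replacing $P$ by $-P$, we may assume $P(y)>0$. For $Y=\sum c_iY_i$ with $c\in\R^m$,
\[
P(y\cdot(\tau Y))=P(y)+\tau\,YP(y)+\tfrac{\tau^2}2Ac\cdot c,\qquad P(y\cdot(\tau Y_0))=P(y)-\tau\tr A .
\]
If $A$ has a negative eigenvalue, the first function has a zero for a suitable $c$. If $A\ge0$ and $A\ne0$, the second has a positive zero. If $A=0$, then $b_0=0$, so $[Y_i,Y_j]P=b_{ij}\ne0$ for some $i,j$. Then some $Y_lP$ does not vanish identically, and for $Y=Y_l$ the first function is affine and nonconstant.

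\emph{Step 2: if $b\neq0$, then $b\cdot\hat b>0$.} Let $Z$ be a basis vector of weight two, and let $b_Z,\hat b_Z$ be the corresponding components. By the Baker--Campbell--Hausdorff formula, $P((\tau Z)\cdot y')=P(y')+\tau b_Z$. Therefore
\[
\hat b_Z=\frac{d}{d\tau}\Big|_{\tau=0}\int_{\{P+\tau b_Z>0\}}\phi\,dy'=\gamma\,b_Z,\qquad\gamma=\int_{\{P=0\}}\frac{\phi}{|\nabla P|}\,dS .
\]
Here we used the coarea formula, noting that the Euclidean gradient $\nabla P$ never vanishes when $b\ne0$. The sets $\{P=0\}$ and $\{\Gamma>0\}$ are dilation invariant, and $\eta>\eta\circ\delta_{1/\theta}$ somewhere on the dilation orbit of any nonzero point. So $\gamma>0$ by Step 1.

\emph{Step 3: if $b=0$, then $A^\circ:\hat A^\circ>0$.} Now $m\ge2$ and $P$ is a quadratic harmonic polynomial on $\R^m$. Let $H$ be the quadratic harmonic polynomial for which $(m+2)H$ is the projection of $1_{\{P>0\}}$ onto the spherical harmonics of degree two in $L^2(S^{m-1})$. We have $\Delta(H\log|\by|)=(m+2)H/|\by|^2$. By the Fredholm alternative on the sphere, there is a function $w_0(\by)$, homogeneous of degree two, such that $w=H\log|\by|+w_0$ solves $\cL w=\Delta w=1_{\{P>0\}}$. Since $Dw=w+H\log\theta$, Lemma \ref{lem:identity} gives $\Pi1_{\{P>0\}}=H\log(1/\theta)$. Hence $A^\circ:\hat A^\circ$ is a positive multiple of
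\[
\int_{S^{m-1}}PH=\frac1{m+2}\int_{S^{m-1}}P^+>0 .
\]

\emph{Step 4.} On the sphere $\{|P|=1\}$ of $\cH$ we have $b\cdot\hat b\ge0$. On its compact subset where $A^\circ:\hat A^\circ\le0$, Steps 2 and 3 show that $b\cdot\hat b$ has a positive lower bound. So for $K$ large, $A^\circ:\hat A^\circ+Kb\cdot\hat b$ is positive on the whole sphere. By compactness and homogeneity, the norm $\|P\|^2=|A^\circ|^2+K|b|^2$ has the required property.
\end{proof}

To pass from these models to $u$ we use Chebyshev's inequality in the following form. If $E\subset B_1$ satisfies $\{v>0\}\subset E\subset\{v\ge0\}$ up to null sets, and $\|v-q\|_2\le\tau$, then
\begin{equation}\label{eq:cheb}
|\Pi1_E-\Pi1_{\{q>0\}}|\le C\big(|B_1\cap\{|q|\le\sqrt\tau\}|+\min\{\tau,1\}\big).
\end{equation}
For $q\in\cH$ with $\|q\|=1$, the right side tends to $0$ with $\tau$, uniformly in $q$ by compactness. For $q=a+\ell$ with $|a|+|\ell|=1$, it is at most $C\sqrt\tau$.

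\begin{theorem}\label{thm:growth}
We have $\|P_k\|\le C$, and hence $\|u_k-h_k\|_2\le C$, for all $k\ge0$ and $\xi\in\cU$.
\end{theorem}

\begin{proof}
We first write $g_k$ as a superposition of characteristic functions. Let $x$ be the projection of $\xi$ to $\Omega$ and put $f_0=f(x,\cdot)$. At each point, let $\bar g$ be the element of $[f_0(u-),f_0(u+)]$ closest to $g$, and set $\bar g_k=\bar g\circ\Phi_\xi\circ\delta_{r_k}$. Then $|\bar g_k|\le1$ and $|g_k-\bar g_k|\le\omega(Cr_k)$ a.e.\ in $B_1$. For $\sigma\in(-1,1)$ let
\[
E_k^\sigma=B_1\cap\{\bar g_k>\sigma\},\qquad t_\sigma=\sup\{t:f_0(t)\le\sigma\}\in[-\infty,\infty].
\]
Because $f_0$ is nondecreasing, we have in $B_1$
\begin{equation}\label{eq:level}
\{u_k>r_k^{-2}t_\sigma\}\subset E_k^\sigma\subset\{u_k\ge r_k^{-2}t_\sigma\}.
\end{equation}
Since $\bar g_k=-1+\int_{-1}^11_{E_k^\sigma}\,d\sigma$, inequality \eqref{eq:rec} becomes
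\begin{equation}\label{eq:rec2}
\Big\|P_{k+1}-P_k+\int_{-1}^1\Pi1_{E_k^\sigma}\,d\sigma\Big\|\le\e_k:=C(1+k)r_k+C\omega(Cr_k).
\end{equation}
If $r_0$ is small, the Dini condition gives $\sum_k\e_k\le C$.

Let $M\geq1$ be a large constant, to be chosen, which is at least the bound for $\|P_{k+1}-P_k\|$. Suppose that $\|P_k\|>M$ for $k_1\le k\le k_2$. We claim that
\begin{equation}\label{eq:mono}
\|P_{k_2}\|\le\|P_{k_1}\|+C .
\end{equation}
This proves the theorem: if $k_1$ is minimal for a given $k_2$, then either $k_1=0$ or $\|P_{k_1}\|\le2M$.

Put $\nu_k=P_k/\|P_k\|$. For any $R\in\cH$,
\[
\|P_k+R\|\le\|P_k\|+\langle\nu_k,R\rangle+\frac{\|R\|^2}{2\|P_k\|}.
\]
Take $R=P_{k+1}-P_k$, for which $\|R\|^2\le C\|R\|$. By \eqref{eq:rec2},
\[
\|P_{k+1}\|-\|P_k\|\le\int_{-1}^1I_k(\sigma)\,d\sigma+C\e_k,\qquad I_k(\sigma)=-\langle\nu_k,\Pi1_{E_k^\sigma}\rangle+\frac CM\|\Pi1_{E_k^\sigma}\|.
\]
It is therefore enough to show that
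\begin{equation}\label{eq:sum}
\sum_{k_1\le k<k_2}I_k(\sigma)\le C\qquad\text{for each }\sigma\in(-1,1).
\end{equation}

If $t_\sigma$ is infinite, then $1_{E_k^\sigma}$ is constant and $I_k(\sigma)=0$. Otherwise put
\[
v_k=u_k-\frac{t_\sigma}{r_k^2},\qquad h_k^\sigma=\frac{a-t_\sigma}{r_k^2}+\frac\ell{r_k},\qquad N_k=\frac{|a-t_\sigma|}{r_k^2}+\frac{|\ell|}{r_k},\qquad\rho_k=\frac{N_k}{\|P_k\|}.
\]
By \eqref{eq:exp}, $\|v_k-h_k^\sigma-P_k\|_2\le C$. Also $N_{k+1}\ge4N_k$ and $\|P_{k+1}\|\le2\|P_k\|$, so
\begin{equation}\label{eq:double}
\rho_{k+1}\ge2\rho_k\qquad\text{for }k_1\le k<k_2 .
\end{equation}
We separate the indices according to a small threshold $\e>0$.

If $\rho_k\le\e$, then $\big\|v_k/\|P_k\|-\nu_k\big\|_2\le C(\e+1/M)$. By \eqref{eq:level}, \eqref{eq:cheb} and Lemma \ref{lem:key}, we can fix $\e$ small and $M$ large, independently of $\sigma$, $\xi$ and $u$, so that
\[
I_k(\sigma)\le-\frac{c_0}2+\frac CM\le0 .
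\]

If $\rho_k>\e$, then $\|v_k/N_k-h_k^\sigma/N_k\|_2\le C/\rho_k$. By \eqref{eq:level} and \eqref{eq:cheb},
\[
I_k(\sigma)\le C|\Pi1_{E_k^\sigma}|\le C\rho_k^{-1/2}+C|\Pi1_{\{h_k^\sigma>0\}}| .
\]
By \eqref{eq:double}, the first terms sum to at most $C\e^{-1/2}$. If $\ell=0$, the second terms vanish. If not, Lemma \ref{lem:affine} bounds them by $C\beta_k1_{\{\beta_k<1\}}$, where $\beta_k=|a-t_\sigma|/(r_k|\ell|)$. Since $\beta_{k+1}=\beta_k/\theta$, their sum is also bounded. This proves \eqref{eq:sum}, and with it \eqref{eq:mono}.
\end{proof}

\section{Optimal Regularity}\label{sec:reg}

Theorem \ref{thm:growth} holds at every point of $\cU$, whether or not it lies on the free boundary. So the passage to second derivatives needs no further case analysis.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Fix $1\le i,j\le m$ and $\zeta\in C_c^\infty(B_1)$ with $\int\zeta=1$. For $\xi\in\cU$, let $W_k(\xi)$ be the pairing of the distribution $V_i^{\xi,r_k}V_j^{\xi,r_k}u_k$ with $\zeta$. The contribution of $u_k-h_k$ is bounded, by Theorem \ref{thm:growth} and integration by parts. The contribution of $h_k$ is bounded by \eqref{eq:approx}, because $Y_iY_j\ell=0$ and $|\ell|\le C$. Thus $|W_k|\le C$ on $\cU$.

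Let $w=\tilde X_i\tilde X_ju$, and let $\psi$ be a test function supported in the interior of $\cU$. For small $y$, let $\psi_y\,d\xi$ be the push-forward of $\psi\,d\xi$ by the diffeomorphism $\xi\mapsto\Phi_\xi(y)$. For large $k$,
\[
\int W_k\psi\,d\xi=\int\zeta(y)\,\langle w,\psi_{\delta_{r_k}y}\rangle\,dy .
\]
For smooth $u$ this is Fubini's theorem, and both sides are continuous in $u\in L^2$. As $y\to0$ we have $\psi_y\to\psi$ in $C_c^\infty$. Letting $k\to\infty$ gives $|\langle w,\psi\rangle|\le C\|\psi\|_{L^1}$.

Since $u$ does not depend on $h$, we have $w=X_iX_ju$. So $|X_iX_ju|\le C$ in a neighborhood of $x_0$ which does not depend on $u$. The bound for $X_0u=g-\sum X_i^2u$ follows, and we finish by covering $\overline{\Omega'}$ with finitely many such neighborhoods.
\end{proof}

\begin{remark}\rm
Local boundedness of $X_iX_ju$ persists under the condition $\p_tf\ge-K$ of \cite{S}. Indeed, $Lu\in L^\infty$ makes $u$ locally H\"older continuous \cite{RS}. Where $|u|<R$, one applies the theorem to $f(x,t)+K\max\{\min\{t,R\},-R\}-Ku(x)$. Some one-sided condition is necessary, by \cite{AW}.
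\end{remark}

\section{Branch Points in Carnot Groups}\label{sec:fb}

From now on $G=\R^N$ is a Carnot group with Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$, and $L=\sum X_i^2$. The layers are orthogonal, $X_1,\dots,X_m$ is an orthonormal basis of $\g_1=\R^m$, and $\by$ is the component of $y$ in $\g_1$. Balls $B_r(y)$ are now Carnot--Carath\'eodory balls, so $|\by|\le1$ in $B_1=B_1(0)$. For $c\in\g_1$ put $X_c=\sum c_iX_i$. For $Z\in\g$ put
\[
d_\tau u(y)=u((\tau Z)\cdot y)-u(y),\qquad Z^Ru=\lim_{\tau\to0}\frac{d_\tau u}\tau .
\]
The right-invariant field $Z^R$ commutes with $L$; such fields are used for the one-phase problem in \cite{DGP}. We write \eqref{eq:two} as $Lu=F(u)$ and set $\l=\min\{\l_+,\l_-\}$. We also fix $\psi(y)=c_1|y|^2$, with $c_1>0$ so small that $L\psi\le\l$ in $B_1$.

We use the weak maximum principle for $L$, Kato's inequality $Lw^+\ge1_{\{w>0\}}Lw$, and two estimates from \cite{CDG}. First, nonnegative weak subsolutions are locally bounded in terms of their $L^2$ norm. Second, there are $p>0$ and $K>1$ such that nonnegative weak supersolutions in $B_{Kr}$ satisfy $|B_r|^{-1}\int_{B_r}w^p\le C(\operatorname{ess\,inf}_{B_r}w)^p$.

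By Theorem \ref{thm:reg}, $\nabla_Hu$ is locally Lipschitz for the Carnot--Carath\'eodory distance. We also need to control derivatives in the other directions.

\begin{lemma}\label{lem:lip}
The solution $u$ is locally Lipschitz in the Euclidean sense, and $(Z^Ru)^\pm$ are weak subsolutions for every $Z\in\g$.
\end{lemma}

\begin{proof}
Since $F$ is nondecreasing, $w=d_\tau u$ satisfies $wLw\ge0$. So $w^\pm$ are subsolutions. Caccioppoli's inequality and H\"ormander's estimate \cite{H} give $\|w\|_{H^\kappa(O)}\le C\|w\|_{L^2(O')}$ for $O\Subset O'$, where we may take $\kappa\in(0,1)$ irrational. We iterate this in the standard way, with all norms taken on shrinking compact subsets.

Suppose $\|d_\tau u\|_{L^2}\le C|\tau|^\alpha$, where $\alpha<1$ is a multiple of $\kappa$. This holds for $\alpha=0$. Then
\[
\|d_{2\tau}u-2d_\tau u\|_{L^2}=\|d_\tau d_\tau u\|_{L^2}\le C|\tau|^\kappa\|d_\tau u\|_{H^\kappa}\le C|\tau|^{\alpha+\kappa}.
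\]
As $\alpha+\kappa\ne1$, summing over dyadic multiples of $\tau$ gives $\|d_\tau u\|_{L^2}\le C|\tau|^{\min\{\alpha+\kappa,1\}}$. After finitely many steps the exponent is $1$, and local boundedness of subsolutions gives $|d_\tau u|\le C|\tau|$.

The fields $Z^R$ span the tangent space, so $u$ is locally Lipschitz. Finally, $(d_\tau u/\tau)^\pm\to(Z^Ru)^\pm$ almost everywhere and boundedly, with horizontal gradients bounded in $L^2_{\rm loc}$.
\end{proof}

\begin{lemma}\label{lem:nondeg}
If $y_0\in\overline{\{\pm u>0\}}$ and $u$ is a solution near $\overline{B_r(y_0)}$, then $\sup_{B_r(y_0)}(\pm u)\ge cr^2$, where $c>0$ depends only on $G$ and $\l$.
\end{lemma}

\begin{proof}
By symmetry, approximation, translation and scaling, assume $y_0=0$, $u(0)>0$ and $r=1$. Then $u-\psi$ is a subsolution in $B_1\cap\{u>0\}$. It is positive at $0$ and nonpositive where $u=0$. So it is positive somewhere on $\p B_1$, and $c=\min_{\p B_1}\psi$ works.
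\end{proof}

Let $u_r=r^{-2}u\circ\delta_r$, which solves the same equation. The next lemma shows that blow-ups are Euclidean. It plays the role of the vanishing of the time derivative in \cite{SUW3}.

\begin{lemma}\label{lem:blowup}
Suppose $u(0)=0$ and $\nabla_Hu(0)=0$. Every sequence $r\to0$ has a subsequence along which
\[
u_r\to U(\by),\qquad Z^Ru_r\to\bar Z\cdot\nabla U(\by)\quad\text{for all }Z\in\g,\qquad\text{in }L^\infty_{\rm loc}(G).
\]
Here $U$ solves \eqref{eq:euclid} in $\R^m$, $D^2U$ is bounded, and $U(0)=|\nabla U(0)|=0$. If $0\in\p\{\pm u>0\}$, then $0\in\p\{\pm U>0\}$.
\end{lemma}

\begin{proof}
The functions $X_iX_ju_r$ are uniformly bounded on compact sets, with a bound that does not depend on the set for small $r$. So $u_r\to u_*$ and $\nabla_Hu_r\to\nabla_Hu_*$ locally uniformly along a subsequence. The limit has bounded $X_iX_ju_*$, and $Lu_*=F(u_*)$ in $\{u_*\ne0\}$.

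For $Z\in\g_j$ we have $Z^Ru_r=r^{j-2}(Z^Ru)\circ\delta_r$. If $j\ge3$, this tends to zero by Lemma \ref{lem:lip}. Let $j=2$, and put $v=(Z^Ru)^+$, $M_r=\operatorname{ess\,sup}_{B_r}v$ and $M_0=\lim_{r\to0}M_r$. The weak Harnack inequality for $M_{Kr}-v$ gives
\[
\frac1{|B_r|}\int_{B_r}(M_{Kr}-v)^p\le C(M_{Kr}-M_r)^p\to0 .
\]
Thus $v\circ\delta_r\to M_0$ locally in measure. If $M_0>0$, it follows that $Z^Ru_*\equiv M_0$, that is,
\[
u_*((\tau Z)\cdot y)=u_*(y)+M_0\tau .
\]
Then $Lu_*$ is invariant under these left translations. But it equals $\l_+$ near the point $Z$ and $-\l_-$ near the point $-Z$, a contradiction. Hence $M_0=0$. The same applies to $-Z$, so $Z^Ru_r\to0$ in $L^\infty_{\rm loc}$ for all $Z\in\g_2\oplus\dots\oplus\g_s$.

It follows that $u_*=U(\by)$. Since $D^2U=0$ a.e.\ on $\{U=0\}$, $U$ solves \eqref{eq:euclid}. For $c\in\g_1$, the field $c^R-X_c$ annihilates the coordinates $\by$. It is therefore a combination, with smooth coefficients, of fields $Z^R$ from the higher layers. This gives the convergence of $c^Ru_r$. The last assertion follows from Lemma \ref{lem:nondeg}.
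\end{proof}

The following is the directional monotonicity lemma of \cite{SUW2}. We prove it with difference quotients, since $Z^Ru$ is not known to be continuous.

\begin{lemma}\label{lem:direction}
There is $\e_0>0$ such that, if $u$ is a solution in $B_2$, $Z\in\g$ and $Z^Ru\ge|u|-\e_0$ a.e.\ in $B_1$, then $Z^Ru\ge0$ a.e.\ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $2\e_0=\min_{\p B_{1/4}}\psi$. For small $\tau\in(0,1)$, the continuous function $w=d_\tau u/\tau-|u|$ satisfies $w\ge-2\e_0$ in $B_{3/4}$. Put $\hat u=u+d_\tau u$. By Kato's inequality,
\[
Lw\le\frac{F(\hat u)-F(u)}\tau-|F(u)| .
\]
In $\{w<0\}$ we have $\hat u<u+\tau|u|$. Where $u>0$, the right side is at most $-\l_+$, because $F\le\l_+$. Where $u\le0$ we have $\hat u<0$, and the right side is $-\l_-$ or $-\l_-/\tau$. So $Lw\le-\l$ in $\{w<0\}$.

Suppose that $w(y_0)<0$ for some $y_0\in B_{1/2}$. Then $w(y)+\psi(y_0^{-1}\cdot y)$ is a supersolution in $B_{1/4}(y_0)\cap\{w<0\}$. It is negative at $y_0$ and nonnegative on the boundary, which is impossible. Hence $d_\tau u\ge0$ in $B_{1/2}$, and we let $\tau\to0$.
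\end{proof}

We will use two Euclidean classification results.
\begin{itemize}
\item[(a)] Let $U$ solve \eqref{eq:euclid} in $\R^m$ with $D^2U$ bounded, $\nabla U(0)=0$ and $0\in\p\{U>0\}\cap\p\{U<0\}$. Then $U=\frac{\l_+}2((\by\cdot e)^+)^2-\frac{\l_-}2((\by\cdot e)^-)^2$ for some unit vector $e$ \cite{SUW1}.
\item[(b)] A blow-up of a nonnegative solution of \eqref{eq:euclid} at a point of $\p\{U>0\}$ is either a nonzero quadratic polynomial or $\frac{\l_+}2((\by\cdot e)^+)^2$ for some unit vector $e$. This is Caffarelli's alternative; see \cite{PSU}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:fb}]
For a unit vector $e\in\g_1$ let $\cC_\e(e)=\{Z\in\g:Z\cdot e\ge\e|Z|\}$.

\emph{Step 1: monotonicity.} Suppose that $u(0)=0$, $\nabla_Hu(0)=0$, and that one limit in Lemma \ref{lem:blowup} has the form
\begin{equation}\label{eq:oneD}
U=\tfrac{\mu_+}2((\by\cdot e)^+)^2-\tfrac{\mu_-}2((\by\cdot e)^-)^2,\qquad\mu_\pm\ge0 .
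\end{equation}
Fix $\e\in(0,\frac14)$. For unit vectors $Z\in\cC_\e(e)$ we have $\e^{-1}\bar Z\cdot\nabla U\ge|U|$ in $B_1$. By Lemma \ref{lem:blowup} and linearity in $Z$, there is a single $r$ for which Lemma \ref{lem:direction} applies to $u_r$ and all these $\e^{-1}Z$. So $Z^Ru_r\ge0$ a.e.\ in $B_{1/2}$ for all $Z\in\cC_\e(e)$.

At the origin $Z^R=Z$ and $X_c=c$. By continuity of these fields, $u_r$ is nondecreasing near $0$ in every constant Euclidean direction of $\cC_{2\e}(e)$, and along $X_c$ for $c\in\g_1\cap\cC_{3\e}(e)$. We now undo the dilation. Near $0$, the function $u$ is nondecreasing in an open cone of Euclidean directions containing $e$, and
\begin{equation}\label{eq:cone}
X_cu\ge0\qquad\text{for all }c\in\g_1\cap\cC_{3\e}(e).
\end{equation}

\emph{Step 2: the graphs.} At the branch point $0$, Lemma \ref{lem:blowup} and (a) give \eqref{eq:oneD}. The origin lies on the boundary of both $\{u>0\}$ and $\{u<0\}$. Monotonicity in a cone therefore makes these sets, near $0$, the strict epigraph and the strict subgraph of Lipschitz functions $\varphi_+\ge\varphi_-$ on $e^\perp$. Near $0$ the vector $X_e$ points strictly into the cone, so $X_e\cdot\mathbf n>0$. Hence the horizontal normal is defined at every point of differentiability of either graph.

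\emph{Step 3: the normal.} Let $y_0$ be a point near $0$ on one of the graphs. We claim that there is a unit vector $e(y_0)\in\g_1$ such that, for every small $\e$, inequality \eqref{eq:cone} holds near $y_0$ with $e(y_0)$ in place of $e$.

If $\nabla_Hu(y_0)\ne0$, take $e(y_0)=\nabla_Hu(y_0)/|\nabla_Hu(y_0)|$ and use the continuity of $\nabla_Hu$. Otherwise we translate $y_0$ to the origin on the left, which preserves the fields $X_c$. By Step 1, it suffices to find one blow-up of the form \eqref{eq:oneD}. If $y_0$ lies on both graphs, this follows from (a).

Suppose instead that $y_0$ lies only on $\p\{u>0\}$; the remaining case is symmetric. Then $u\ge0$ near $y_0$. Any blow-up $U$ is therefore a nonnegative solution with $0\in\p\{U>0\}$. By \eqref{eq:cone} at the branch point, $U$ is nondecreasing in an open cone of directions of $\R^m$, so it vanishes on the opposite cone. By (b), a blow-up of $U$ at $0$ has the form \eqref{eq:oneD}. By a diagonal argument it is also a blow-up of $u$. This proves the claim.

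Where $X_cu\ge0$, the forward flow of $X_c$ preserves $\{u>0\}$ and the backward flow preserves $\{u<0\}$. Hence $X_c\cdot\mathbf n\ge0$ at the points of differentiability of both graphs. By the claim, the horizontal normal is within $C\e$ of $e(y_0)$ at all such points sufficiently close to $y_0$. So the horizontal normal, which is defined on a dense subset of each graph, has a limit at every point $y_0$ of the graph. It therefore extends continuously, and its value at $0$ is $e$.
\end{proof}

\end{document}
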